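\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theo}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rk}[lemma]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\coker}{coker}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cc}{\mathfrak c}
\newcommand{\z}{\mathfrak z}

\title{The Dimension of the Variety of Commuting Triples of Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We work over an algebraically closed field whose characteristic is neither 2 nor 3.
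For all sufficiently large $n$, we prove that the variety of triples of commuting nilpotent $(n\times n)$-matrices has dimension $[16n^2/15]$, less one if $n\equiv\pm1\pmod{15}$.
Without the nilpotency condition the dimension is greater by three.
There are at most three irreducible components of maximal dimension, and we describe them.
In characteristic $p\geq5$ this determines, for large $n$, the dimension of the variety of $n$-dimensional modules for $({\mathbb Z}/p{\mathbb Z})^3$ and the Krull dimension of the cohomology of the third Frobenius kernel of $\GL(n)$.
It also shows that commuting pairs of matrices, taken up to conjugacy, depend on $n^2/15+O(1)$ parameters.
\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ whose characteristic is neither 2 nor 3.
Put $G=\GL(n,k)$ and $\g=\mathfrak{gl}(n,k)$, and write $\N$ for the nilpotent cone of $\g$.
For $V\subseteq\g$ let $\C_r(V)$ be the set of $r$-tuples of commuting elements of $V$.
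The variety $\C_2(\g)$ is irreducible of dimension $n^2+n$ \cite{mt,ger}, and $\C_2(\N)$ is irreducible of dimension $n^2-1$ \cite{bar,prem}.
For long tuples, Levy, Ngo and \v Sivic \cite{lns} proved that $\dim\C_r(\N)=(r+1)[n^2/4]$ when $r\geq7$ and $n\geq4$.
The largest components in that range consist of tuples in which all products vanish.

Triples follow neither pattern.
Guralnick \cite{gur} proved that $\C_3(\g)$ is reducible for large $n$ by constructing a family of dimension about $17n^2/16$, and Holbrook and Omladi\v c \cite{ho} refined the construction.
The problem of finding good upper bounds was raised in \cite[\S4]{gn}.
To our knowledge the leading term of the dimension has not been determined before.
The survey \cite[Table 1]{jel}, which uses the language of Quot schemes, records no description of any component other than the principal one.

One reason to study these varieties comes from cohomology.
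Suppose $k$ has characteristic $p>0$, and let $\N_1$ be the set of matrices with zero $p$-th power.
By Suslin, Friedlander and Bendel (\cite[Lemma 1.7]{sfb1}, \cite[Thm. 5.2]{sfb2}), $\C_r(\N_1)$ is homeomorphic to the maximal spectrum of $H^{ev}(G_r,k)$, where $G_r$ is the $r$-th Frobenius kernel.
It is also the variety of $n$-dimensional modules for $({\mathbb Z}/p{\mathbb Z})^r$.
Our starting point was the paper \cite{levy}, in which Levy found its components for $p=r=2$.

A point of $\C_3(\N)$ is a module $N$ over a polynomial ring in three variables, killed by a power of the ideal $\m$ generated by the variables.
For a triple $s=(s_0,s_1,s_2)$ with sum $n$, let $\C(s)$ be the set of $N\in\C_3(\N)$ such that $\dim\m^iN/\m^{i+1}N=s_i$ for $i=0,1,2$.
Put
$$Q(s)=2s_0s_1+2s_1s_2-s_0s_2-s_0^2-s_1^2-s_2^2 .$$
Then
\begin{equation}\label{square}
4\bigl(n^2-15Q(s)\bigr)=(15s_1-7n)^2+15(s_0-s_2)^2 .
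\end{equation}
We call $s$ {\it optimal} if it maximizes $Q$ among integer triples with sum $n$.
An optimal triple is within a bounded distance of $\frac n{15}(4,7,4)$, and \eqref{square} gives the following table.
$$\begin{array}{l|cccccccc}
n \bmod 15 & 0&\pm1&\pm2&\pm3&\pm4&\pm5&\pm6&\pm7\\ \hline
n^2-15\max Q & 0&16&4&9&1&10&6&4\\
\mbox{number of optimal triples} & 1&3&2&1&1&2&2&1
\end{array}$$
Thus $q(n):=\max Q$ equals $[n^2/15]-1$ if $n\equiv\pm1\pmod{15}$, and $[n^2/15]$ otherwise.

\begin{theo}
Let $n$ be sufficiently large.

(a) The dimension of $\C_3(\N)$ is $n^2+q(n)$.
Its irreducible components of this dimension are the closures of the sets $\C(s)$ with $s$ optimal.

(b) The dimension of $\C_3(\g)$ is $n^2+q(n)+3$.
Its irreducible components of this dimension are obtained from those in (a) by adding scalar matrices.
\end{theo}

\begin{coro}
Let $n$ be sufficiently large.

(a) In characteristic $p\geq5$, the variety of $n$-dimensional $({\mathbb Z}/p{\mathbb Z})^3$-modules and the ring $H^{ev}(G_3,k)$ have dimension $n^2+q(n)$.

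(b) The number of parameters (modality) of $G$ acting on $\C_2(\g)$ is $q(n)+3$.

(c) For $d\geq n/3$, the Quot scheme of length $n$ quotients of ${\mathcal O}_{{\mathbb A}^3}^{\,d}$ has dimension $dn+q(n)+3$.
\end{coro}

The lower bound is a count of equations of the kind made in \cite{gur,ho,gn}, and for cyclic modules in \cite{sivic}; we claim no novelty for it.
The new result is the upper bound, which has to cover modules of arbitrary Loewy length.

We prove it by studying a sequence of families whose dimensions are asymptotically as large as possible.
In Section 2 we compare such a family with one obtained by deleting Jordan blocks.
In Section 3 we compare it with families obtained by adding or removing copies of a small module.
These comparisons give linear relations between the dimensions of various Hom and Ext spaces.
In Sections 4 and 5 we deduce that the radical layers are asymptotically in the ratio $4:7:4$, and in Section 6 we pass to the exact statement.
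Counting pairs consisting of a module and a quotient in two ways is a standard device (see for example \cite{el}), and our use of it resembles symmetrization in extremal graph theory.
The argument gives no explicit bound on how large $n$ must be.

{\it Notation.}
Let $S$ be the local ring of ${\mathbb A}^3$ at the origin and $\m$ its maximal ideal.
Apart from free modules and their submodules, all $S$-modules are finite-dimensional.
We write $N^*$ for the $k$-dual of $N$, and $N[I]$ for the submodule killed by an ideal $I$.
The integer part of a number $t$ is $[t]$.
Put $e(T,N)=\dim\Ext^1(T,N)-\dim\Hom(T,N)$.
The space $\Ext^i(T,N)$ is naturally dual to $\Ext^{3-i}(N,T)$, and the alternating sum of these dimensions is zero, so $e(T,N)=e(N,T)$.
If $J$ is an ideal of finite colength, and $N=F/K$ with $F$ free, then
\begin{equation}\label{eformula}
\begin{aligned}
e(S/J,N)&=\dim\Hom(J,N)-\dim N,\\
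e(T,N)&=\dim\Hom(K,T)-({\rm rank}\,F)\dim T .
\end{aligned}
\end{equation}

\section{Centralizers}

Enlarging $k$ does not affect the Theorem.
We therefore assume that $k$ has infinite transcendence degree over the algebraic closure $k_0$ of its prime field.
For an $n$-dimensional module $N$, let $n^2+\delta(N)$ be the dimension of the smallest closed $G$-stable subset of $\C_3(\N)$ which is defined over $k_0$ and contains $N$.
Equivalently, it is the largest transcendence degree over $k_0$ of the entries of the three matrices, as the basis of $N$ varies.
We have $\delta(N^*)=\delta(N)$, and the maximum of $\delta(N)$ is $\delta(n):=\dim\C_3(\N)-n^2$.

Let $P_s\subseteq G$ be the block lower triangular group with block sizes $s=(s_0,s_1,s_2)$.
Let $X_s$ be the variety of commuting triples of strictly block lower triangular matrices.

\begin{lemma}\label{lower}
Suppose $s_0\leq s_1\leq2s_0$ and $0\leq s_2\leq s_1$.
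Then $\C(s)$ is non-empty and each of its components has dimension at least $n^2+Q(s)$.
In particular $\delta(n)\geq q(n)$ for large $n$.
\end{lemma}

\begin{proof}
A suitable direct sum of cyclic modules with Hilbert functions $(1,i,j)$, where $i\in\{1,2\}$ and $0\leq j\leq i$, belongs to $\C(s)$.
The radical filtration makes $\C(s)$ a bundle over $G/P_s$ whose fibre is open in $X_s$.
Now $X_s$ is defined by $3s_0s_2$ equations in $3(s_0s_1+s_1s_2+s_0s_2)$ variables, and $3s_0s_1+3s_1s_2=\dim P_s+Q(s)$.
\end{proof}

In the next two lemmas $x,y,z$ is a basis of the linear forms over $k_0$, and $\n=(x,y)$.

\begin{lemma}\label{blocks}
Let $t$ be the total size of the $m$ largest Jordan blocks of $z$ on $N$ (blocks of size zero being allowed).
There is a module $N'$, on which $z$ has precisely the remaining blocks, such that
$$\delta(N)\leq\delta(N')+m\bigl(\dim N'/\n N'+\dim N'[\n]+t\bigr).$$
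\end{lemma}

\begin{proof}
Put $z$ in Jordan form, and write $k^n=V'\oplus V''$, where $V''$ carries the $m$ largest blocks.
The centralizer of $z$ in $\g$ is $\z=\z'\oplus W\oplus W'\oplus\z''$.
Here $\z'$ and $\z''$ are the centralizers on $V'$ and $V''$, while $W=\Hom_{k[z]}(V'',V')$ and $W'=\Hom_{k[z]}(V',V'')$.

The variety $\C_2(\z\cap\N)$ has a component $Z$ of dimension at least $\delta(N)+\dim\z$.
As $Z$ is a cone, it meets $\z'\times\z'$.
Let $Z'$ be a component of the intersection, let $\zeta$ be a generic point of $Z'$ over $k_0$, and let $N'$ be the module structure on $V'$ given by $\zeta$ and $z$.
Then $\dim Z'\leq\delta(N')+\dim\z'$.
Because $V''$ carries the largest blocks, $W\cong(N')^m$ and $W'\cong(N'^*)^m$ as modules.

The $W$-component of the equation $[x,y]=0$ is a homogeneous linear system in the $W$-components of $x$ and $y$.
Its coefficients depend on the diagonal components, and its rank at $\zeta$ is $\dim\n W$.
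Hence, in the local ring of $Z$ at $\zeta$, these $2\dim W$ coordinates lie in the ideal generated by $\dim W+\dim W/\n W$ of them.
The same applies to $W'$.
So near $\zeta$ the subvariety $Z'$ is cut out of $Z$ by
$$\dim W+\dim W'+m\bigl(\dim N'/\n N'+\dim N'[\n]\bigr)+2\dim\z''$$
equations.
This number bounds $\dim Z-\dim Z'$.
Since $\dim\z''\leq mt$, the lemma follows.
\end{proof}

Put $c=\limsup\delta(n)/n^2$, so that $1/15\leq c\leq2$.
Fix a non-principal ultrafilter on ${\mathbb N}$.
Until the end of Section 5, limits and the symbols $o$, $O$ refer to this ultrafilter.
A sequence $N=(N_i)$ of modules of dimensions $n_i\to\infty$ will be called {\it extremal} if $\delta(N_i)/n_i^2\to c$.
Such sequences exist, and the dual of an extremal sequence is extremal.

We suppress the index $i$.
Thus modules, ideals, maps and vectors attached to an extremal $N$ are sequences, and assertions about them hold on a set of indices belonging to the ultrafilter.
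The {\it size} of a vector space $V$ is
$$|V|=\lim\frac{\dim V}{2cn}.$$
We put $\nu=|N|=1/(2c)$, and note that
\begin{equation}\label{nu}
\nu\leq 15/2 .
\end{equation}
Our first aim is to prove equality.
A space is {\it negligible} if its size is zero, and a linear map is negligible if its image is.
A property holds for {\it almost all} elements of $V$ if it holds on a subspace of negligible codimension.

Given an extremal $N$, both $cn^2-\delta(N)$ and $\max_{0\leq j\leq2n}(\delta(j)-cj^2)$ are $o(n^2)$.
We may therefore choose positive integers $m=o(n)$ such that both are $o(mn)$.
The letter $m$ has this meaning in the rest of this section and in Section 3.
For any module $N'$ of dimension $n'\leq2n$ we then have
\begin{equation}\label{extremal}
\delta(N')-\delta(N)\leq c(n'^2-n^2)+o(mn).
\end{equation}

\begin{lemma}\label{short}
Let $N$ be extremal.

(a) There is a fixed integer $\ell$ such that $|\m^\ell N|=0$.

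(b) If $|z^3N|>0$, then there is an extremal $N'$ such that $|z^3N'|>0$ and $|N'/\n N'|+|N'[\n]|\geq4$.
\end{lemma}

\begin{proof}
Lemma \ref{blocks} and \eqref{extremal} give
$$ct(2n-t)\leq m\bigl(\dim N'/\n N'+\dim N'[\n]+t\bigr)+o(mn).$$
The right-hand side is $O(mn)$.
Hence $t=O(m)=o(n)$, and $N'$ is extremal.
The blocks of $z$ on $N'$ have size at most $t/m=O(1)$, so some fixed power of $z$ is negligible on $N$.
Applying this to each variable proves (a).
In (b) we have $|z^3N'|=|z^3N|>0$.
Every deleted block therefore has size at least 4, so $t\geq4m$.
Now divide the displayed inequality by $2cmn$.
\end{proof}

\section{Extensions}

The first lemma concerns individual modules.
A generic choice will mean one that is generic over a field of definition of all the preceding data.

\begin{lemma}\label{count}
Let $T$ be a module defined over a field $L\subseteq k$ of finite transcendence degree $\tau$ over $k_0$.

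(a) If $T$ is a quotient of $N$, then the kernel $N'$ of a generic map $N\to T$ satisfies
$$\delta(N)+\dim\Hom(N,T)\leq\delta(N')+e(T,N')+\tau .$$

(b) Given $N'$, let $0\to N'\to N\xrightarrow{\phi}T\to0$ be generic in a subspace of $\Ext^1(T,N')$ of codimension $d$.
Let $H$ be a linear subfunctor of $\Hom(-,T)$, defined over $L$, such that $\phi\in H(N)$.
Then
$$\delta(N)+\dim H(N)\geq\delta(N')+e(T,N')-d-\tau .$$
\end{lemma}

\begin{proof}
Let $t,n',n$ be the dimensions of $T,N',N$.
We estimate in two ways the transcendence degree $\theta$ over $L$ of the matrices of $N$ together with that of a surjection $\phi:N\to T$.

The linear map $\phi$ depends on $nt$ parameters.
After a change of basis depending only on $\phi$, the matrices of $N$ consist of those of $N'$, those of $T$, and a cocycle.
The cocycles form a vector space of dimension $tn'+e(T,N')$.
Since $nt+tn'+n'^2=n^2$, we obtain
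\begin{equation}\label{theta}
\theta\leq n^2+\delta(N')+e(T,N').
\end{equation}
In (b), generic choices of the basis of $N'$, the cocycle and the matrix of $\phi$ make $\theta$ fall short of this bound by at most $d+\tau$.

Now consider the matrices of $N$ first and $\phi$ second.
In (b) this gives $\theta\leq n^2+\delta(N)+\dim H(N)$.
In (a), generic choices give $\theta\geq n^2+\delta(N)-\tau+\dim\Hom(N,T)$.
\end{proof}

Taking $T=k$ in \eqref{theta} gives $\delta(N)\leq\delta(N')+2n$ for every submodule $N'$ of codimension one.
By duality and induction, the quotient of an extremal module by a negligible submodule is extremal.

For the rest of this section and throughout the next, $N$ is extremal.
A module or vector space is {\it small} if its dimension is bounded.
All ideals will be generated by polynomials of bounded degree.
Such objects are defined over fields of bounded transcendence degree, so $\tau=O(1)$ whenever we apply Lemma \ref{count}.
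For a small module $T$ put
$$h(T)=|\Hom(N,T)|,\qquad h'(T)=|\Hom(T,N)|,\qquad e(T)=\lim\frac{e(T,N)}{2cn}.$$
Replacing $(N,T)$ by $(N^*,T^*)$ exchanges $h$ and $h'$ and preserves $e$.
We say that $T$ is {\it abundant} if $h(T')<h(T)$ for every proper submodule $T'$.
Equivalently, composition with any non-zero homomorphism $T\to k$ is non-negligible on $\Hom(N,T)$.

We shall define subspaces of a small space by conditions of negligibility.
This is legitimate: the ultraproduct of a small space is finite-dimensional over the ultrapower of $k$, so each of its subspaces comes from a sequence of subspaces.

\begin{lemma}\label{linear}
Let $\beta:U\times W\to V$ be bilinear, with $W$ small.
Suppose $\beta(-,w)$ is non-negligible for every $w\neq0$.
Then for generic $u_1,\ldots,u_m\in U$ the map $W^m\to V$, $(w_j)\mapsto\sum\beta(u_j,w_j)$, is injective.
\end{lemma}

\begin{proof}
For each index choose a non-zero $w$ for which the rank of $\beta(-,w)$ is least.
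Since $m=o(n)$, the hypothesis shows that all these ranks are at least $m\dim W$.
So each point of ${\mathbb P}(W^m)$ imposes more than $\dim{\mathbb P}(W^m)$ independent linear conditions on $(u_j)$.
\end{proof}

The following lemma expresses the extremality of $N$.
In part (c), $(\Phi,\Psi)$ is one of the pairs of functors
$$\bigl(\Tor_1(-,S/I),\;-\otimes S/I\bigr),\qquad\bigl(\Hom(S/I,-),\;\Ext^1(S/I,-)\bigr),$$
and $\partial_\eta:\Phi T\to\Psi N$ is the connecting map of a class $\eta\in\Ext^1(T,N)$.

\begin{lemma}\label{var}
Let $T$ be a small module.

(a) We have $e(T)\leq\dim T+h(T)$ and $e(T)\leq\dim T+h'(T)$.

(b) If $T$ is abundant then $e(T)=\dim T+h(T)$, and hence $h(T)\leq h'(T)$.

(c) Suppose $e(T)=\dim T+h(T)$.
Let $Z$ be the submodule of $\Phi T$ consisting of those $w$ for which $\eta\mapsto\partial_\eta w$ is negligible.
Then almost all homomorphisms $N\to T$ map $\Phi N$ into $Z$.
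\end{lemma}

\begin{proof}
For any small $T$, define $Z$ as in (c), and let $H(M)$ be the space of maps $M\to T$ which send $\Phi M$ into $Z$.
The classes $\eta$ with $\partial_\eta Z=0$ form a subspace $U\subseteq\Ext^1(T,N)$ of negligible codimension.
Let $0\to N\to N^+\to T^m\to0$ be generic in $U^m$.
By Lemma \ref{linear}, applied to $W=\Phi T/Z$, the connecting map $(\Phi T)^m\to\Psi N$ has kernel $Z^m$.
The projection $N^+\to T^m$ therefore belongs to $H(N^+)^m$.
Restriction to $N$ shows that $\dim H(N^+)\leq\dim H(N)+O(m)$.
Lemma \ref{count}(b) and \eqref{extremal} now give
$$m\,e(T,N)\leq2cmn\dim T+m\dim H(N)+o(mn).$$
That is, $e(T)\leq\dim T+|H(N)|$.
This proves (c) and the first inequality of (a).
The second follows by duality.

If $T$ is abundant, then Lemma \ref{linear} with $W=\Hom(T,k)$ shows that a generic map $N\to T^m$ is surjective.
Its kernel $N'$ has $e(T,N')\leq e(T,N)+O(m)$, by the long exact sequence.
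Lemma \ref{count}(a) and \eqref{extremal} give $h(T)\leq e(T)-\dim T$, which proves (b).
\end{proof}

We call $T$ {\it balanced} if it is abundant and $h(T)=h'(T)$.
Put $a=|N/\m N|=h(k)$.
By Lemma \ref{short}(a) we have $a>0$, so $k$ is abundant.
The same holds for $N^*$, and therefore $k$ is balanced.
Write $N=F/K$, where $F$ is free and $K\subseteq\m F$.
Then Lemma \ref{var}(b) and \eqref{eformula} give
\begin{equation}\label{betti}
|\soc N|=a,\qquad e(k)=a+1,\qquad|K/\m K|=2a+1 .
\end{equation}
For an ideal $I$ put
$$v(I)=|K/(\m K+(K\cap IF))| .$$
A subspace $Y\subseteq N$ will be called {\it deep} if, whenever $v(I)\leq a+1$, almost all elements of $Y$ lie in $IN$.
For such $Y$ and $I$ we have $\nu\geq|Y|+|N/IN|$.
The sum of two deep subspaces is deep.

\begin{lemma}\label{deep}
If $T$ is balanced and $g\in T$, then $\{\iota(g):\iota\in\Hom(T,N)\}$ is deep.
\end{lemma}

\begin{proof}
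Suppose $v(I)\leq a+1$.
Since $e(T)=\dim T+h'(T)$, Lemma \ref{var}(c) applies to $N^*$ and $T^*$, with $\Phi=\Hom(S/I,-)$.
Here $\Phi T^*=(T/IT)^*$.
An extension class is represented by a homomorphism $\theta:K\to T$, and its connecting map is dual to the map
$$\Tor_1(N,S/I)=(K\cap IF)/IK\longrightarrow T/IT$$
induced by $\theta$.

If the submodule $Z$ is non-zero, it contains a non-zero homomorphism $\psi:T\to k$.
Then $\psi\theta$ vanishes on $K\cap IF$ for almost all $\theta$, so the image of $\theta\mapsto\psi\theta$ has size at most $v(I)$.
But by \eqref{eformula} and Lemma \ref{var} this image has size
$$e(T)-e(\ker\psi)+a\geq 1+h(T)-h(\ker\psi)+a>a+1 .$$
Hence $Z=0$, and almost all maps $N^*\to T^*$ kill $N^*[I]$.
Dually, almost all maps $T\to N$ have image in $IN$.
\end{proof}

We also need a way to enlarge a balanced module.
For proper ideals $J\subseteq I$ of bounded colength, define the ideal
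$$Z(J,I)=\{w\in J:\xi(w)\in IN\mbox{ for almost all }\xi\in\Hom(J,N)\}.$$

\begin{lemma}\label{lift}
Suppose $T=S/J$ and $D=(S/I)^*$ are balanced.
Let $J'$ be an ideal of codimension one in $J$ which contains $Z(J,I)$.
Form $E$ from $S/J'\oplus D$ by identifying $J/J'$ with $\soc D$.
Then $E$ is balanced and $h(E)=h(T)+h(D)$.
Moreover $N[J']$ contains a deep subspace of size
$$h(T)+h(D)-h'(D/\soc D).$$
\end{lemma}

\begin{proof}
Take $\Phi=\Tor_1(-,S/I)$ in Lemma \ref{var}(c).
Then $\Phi T=J/IJ$, and the connecting map of the class represented by $\xi:J\to N$ is induced by $\xi$.
So almost all maps $N\to T$ send $\Phi N$ into $J'/IJ$.

There is a natural isomorphism $\Ext^1(-,D)\cong\Phi(-)^*$.
Under it, the class of $0\to D\to E\to T\to0$ is a linear form with kernel $J'/IJ$.
Hence almost all maps $N\to T$ lift to $E$, and $h(E)=h(T)+h(D)$.

A non-zero homomorphism $E\to k$ is either non-zero on $D$ or factors through $T$.
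In both cases composition with it is non-negligible, so $E$ is abundant.
Since $h'(E)\leq h'(T)+h'(D)=h(E)$, it is balanced.
Finally, apply Lemma \ref{deep} to the element $1\in S/J'\subseteq E$.
The kernel of evaluation at this element is $\Hom(D/\soc D,N)$.
\end{proof}

\section{Curvilinear quotients}

By {\it coordinates} we now mean polynomials $x,y,z$ of bounded degree which generate $\m$; they may depend on the index.
Put $\n=(x,y)$ and $T_j=S/(x,y,z^j)$.
The module $T_j$ is self-dual.
The Koszul cohomology of $x,y$ on $N$ consists of the $k[z]$-modules
$$H^0=N[\n],\qquad H^1=\frac{\{(g_1,g_2)\in N^2:yg_1=xg_2\}}{\{(xg,yg):g\in N\}},\qquad H^2=N/\n N,$$
and $\dim H^1=\dim H^0+\dim H^2$.
The Koszul complex of $x,y,z^j$ gives an exact sequence
$$0\to H^0/z^jH^0\to\Ext^1(T_j,N)\to H^1[z^j]\to0 .$$
Consequently
$$h(T_j)=|H^2/z^jH^2|,\qquad h'(T_j)=|H^0[z^j]|,\qquad e(T_j)=|H^1[z^j]| .$$
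Let $u\geq1$ be the least integer such that $|z^uH^2|=0$.
It is at most the integer $\ell$ of Lemma \ref{short}.
Put $\rho=|H^2|$ and $\cc=(x,y,z^u)$.

\begin{lemma}\label{curve}
The module $T_u$ is balanced, with $h(T_u)=\rho=|H^0|$, and the numbers $u,\rho$ are the same for $N^*$ as for $N$.
Furthermore
$$|z^uH^1|=\rho-u,\qquad|z^uH^1/z^{u+1}H^1|\leq1 .$$
In particular $\rho\geq u$ and $a\geq1$.
\end{lemma}

\begin{proof}
The difference $h(T_j)-h(T_{j-1})$ measures the number of Jordan blocks of size at least $j$ in $H^2$.
Since $|z^\ell N|=0$, the module $T_j$ is abundant exactly when $j\leq u$.
Let $u'$ be the corresponding integer for $N^*$.
By Lemma \ref{var}(b), $h(T_j)\leq h'(T_j)$ for $j\leq u$, and the opposite inequality holds for $j\leq u'$.
If $u'<u$ then
$$h(T_u)\leq h'(T_u)=h'(T_{u'})\leq h(T_{u'})<h(T_u),$$
which is absurd.
By symmetry $u=u'$, and so $|H^0|=h'(T_u)=h(T_u)=\rho$.

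It follows that $|H^1|=2\rho$.
Lemma \ref{var} gives $|H^1[z^u]|=u+\rho$ and $|H^1[z^{u+1}]|\leq u+1+\rho$, whence the displayed statements.
Finally $u\leq\rho\leq ua$.
\end{proof}

\begin{lemma}\label{top}
Let $I_1,I_2$ be ideals containing $\n$.
Suppose that $\xi(x)\in I_1N$ and $\xi(y)\in I_2N$ for almost all $\xi\in\Hom(\cc,N)$.
Then $v(yI_1+xI_2)\leq a+1$, and every deep subspace $Y$ satisfies
\begin{equation}\label{main}
\nu\geq|Y|+|N/I_1N|+|N/I_2N|+u .
\end{equation}
\end{lemma}

\begin{proof}
Put $I=yI_1+xI_2$.
There is an exact sequence
$$H^1\xrightarrow{\;\pi\;}N/I_1N\oplus N/I_2N\longrightarrow\n N/IN\longrightarrow0,$$
in which the second map is $(g_1,g_2)\mapsto yg_1-xg_2$.
Every element of $H^1[z^u]$ has the form $(\xi(x),\xi(y))$, so $\pi$ is negligible on $H^1[z^u]$.
By Lemma \ref{curve} its image has size at most $\rho-u$.
Therefore $|N/IN|\geq|N/I_1N|+|N/I_2N|+u$, and it remains to bound $v(I)$.

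The module $K/(K\cap\n F)$ embeds in $F/\n F$, which is free over the discrete valuation ring $S/\n$.
So its generators contribute at most $a$ to $v(I)$.
Next, $H^1\cong(K\cap\n F)/\n K$: we lift $g_1,g_2$ to $F$ and form $yg_1-xg_2$.
Elements of $\ker\pi$ are represented by elements of $K\cap IF$.
The remaining contribution to $v(I)$ thus comes from the generators of $H^1/\ker\pi$, and is at most $|z^uH^1/z^{u+1}H^1|\leq1$.
\end{proof}

The next lemma is the central step.

\begin{lemma}\label{uone}
We have $u=1$ for every choice of coordinates, and $Z(\m,\m)=\m$.
\end{lemma}

\begin{proof}
Choose coordinates for which $u$ is as large as possible.
We first make an observation, which applies equally to $N^*$:
\begin{equation}\label{obs}
\mbox{if $Z(\cc,\cc)\subseteq J'\subset\cc$ and $\dim\cc/J'=1$, then $z^u\in J'$.}
\end{equation}
Indeed, otherwise the ideal $J'$ is $(x',y',z^{u+1})$, where $x'\in x+kz^u$ and $y'\in y+kz^u$.
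The module $E$ of Lemma \ref{lift} is then $S/J'\oplus T_{u-1}$, and $h(E)=2\rho$.
Since $h(T_{u-1})<\rho$, we get $h(S/J')>\rho$.
So the coordinates $x',y',z$ have a larger value of $u$, a contradiction.

If $u=1$ then \eqref{obs} holds for all coordinates, and hence $Z(\m,\m)=\m$.
We therefore suppose $u\geq2$, and show that $\nu>15/2$, contrary to \eqref{nu}.

\medskip
{\it Case 1: $Z(\cc,\m)=\cc$ for one of $N$, $N^*$.}
We may assume this holds for $N$.
The space $N[\cc]$ is deep and has size $\rho$.
If $u\geq3$, then \eqref{main} with $I_1=I_2=\m$ gives $\nu\geq\rho+2a+u\geq8$.

Let $u=2$.
Since $\m^2\subseteq\cc$, the ideal $Z(\cc,\cc)$ contains $\m\cc$.
By \eqref{obs} it also contains $z^2$.
Let $d\in\{0,1,2\}$ be its codimension in $\cc$.
After a linear change of $x,y$, it contains $2-d$ of these two variables.
For each of the other $d$ variables, Lemma \ref{lift} with $I=J=\cc$ supplies a deep subspace of size $2\rho-a$.
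The subspace associated with $y$ is killed by $(x,z^2)$, and that associated with $x$ is killed by $(y,z^2)$.
If both occur, their intersection lies in $N[\cc]$.
So for each value of $d$ there is a deep subspace of size at least $\rho+d(\rho-a)$.
In \eqref{main} we can take $2-d$ of the ideals $I_1,I_2$ to be $\cc$, and the others to be $\m$.
This gives
$$\nu\geq\rho+d(\rho-a)+(2-d)\rho+da+2=3\rho+2\geq8 .$$

{\it Case 2: $Z(\cc,\m)\neq\cc$ for both $N$ and $N^*$.}
Note that $Z(\cc,\cc)\subseteq Z(\cc,\m)$.
By \eqref{obs}, after a linear change of $x,y$, the ideal $Z(\cc,\m)$ formed for $N^*$ is contained in
$$J=(x,z^u)+y\m .$$
Lemma \ref{lift} shows that $S/J$ is balanced for $N^*$, and that $|N/JN|=|N^*[J]|=\rho+a$.
The surjection $N/\m N\to\cc N/JN$ given by multiplication by $y$ therefore has negligible kernel.
For $w\in J$ and $\xi\in\Hom(\cc,N)$ we have $y\xi(w)=w\xi(y)\in JN$.
Hence the ideal $Z(\cc,\m)$ formed for $N$ contains $J$, and so equals $J$.

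By Lemma \ref{lift} again, $S/J$ is balanced for $N$, and $N[J]$ is deep of size $\rho+a$.
Since $x\in Z(\cc,\m)$, we may use \eqref{main} with $I_1=\m$ and $I_2=S$.
Thus
\begin{equation}\label{weak}
\nu\geq|Y|+a+u\qquad\mbox{for every deep }Y.
\end{equation}
If $u\geq3$ this gives $\nu\geq\rho+2a+u\geq8$.

Let $u=2$, so that $J=(x)+\m^2$.
If $Z(J,J)=J$, then restricting to $J$ shows that $\xi(x)\in JN$ for almost all $\xi\in\Hom(\cc,N)$.
Taking $I_1=J$, $I_2=S$ and $Y=N[J]$ in \eqref{main}, we obtain $\nu\geq2(\rho+a)+2\geq8$.
The same argument applies to $N^*$.
So we may assume that $Z(J,J)\neq J$ for both modules.

Put $D=(S/J)^*$.
Since $S/J$ is balanced for $N^*$, we have $h(D)=h'(D)=\rho+a$.
Every non-zero homomorphism $D\to k$ has non-zero composite with some map $S/J\to D$, so $D$ is abundant.
Thus $D$ is balanced for $N$, and likewise for $N^*$.
Also $D/\soc D\cong k^2$.
Apply Lemma \ref{lift} with $I=J$ to both modules.
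For $N$ it gives a deep subspace of size $2\rho$.
For $N^*$ it gives an ideal $J'$ of colength 4 with $|N/J'N|=|N^*[J']|\geq2\rho$.
Now
$$v(J')\leq|(K+J'F)/J'F|=4a-|N/J'N|\leq4a-4 .$$
If $a\leq5/3$ then $v(J')\leq a+1$, and hence $\nu\geq4\rho\geq8$.
If $a>5/3$ then \eqref{weak} gives $\nu\geq2\rho+a+2>23/3$.
Every case contradicts \eqref{nu}.
\end{proof}

We can now bound the Loewy length of $N$, up to a negligible submodule.

\begin{lemma}\label{three}
We have $|\m^3N|=0$, $|\m^2N|=a$ and $\nu\geq4a-\frac12$.
\end{lemma}

\begin{proof}
By Lemma \ref{uone} we can take $I_1=I_2=\m$ in Lemma \ref{top}, so $v(\n\m)\leq a+1$.
The socle of $N$ is deep, and hence almost all of it lies in $\m^2N$.
Thus $|\m^2N|\geq a$.
Dually, $|N[\m^2]|\leq\nu-a$.

Put $\bar N=N/\m N$.
The equality $Z(\m,\m)=\m$ says that $\Ext^1(k,N)\to\Ext^1(k,\bar N)$ is negligible.
So is the dual map $\Ext^2(\bar N,k)\to\Ext^2(N,k)$.
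Consider the connecting map
$$\Hom(K,k)=\Ext^1(N,k)\longrightarrow\Ext^2(N,k^3)=\Ext^1(K,k^3)$$
of the sequence $0\to k^3\to S/\m^2\to k\to0$.
By naturality it is negligible on the image of $\Ext^1(\bar N,k)$, which has size $4a-|N/\m^2N|$.
Using \eqref{betti}, we deduce that
$$|\Hom(K,S/\m^2)|\geq3(2a+1)+4a-|N/\m^2N| .$$
By \eqref{eformula} and Lemma \ref{var}(a), the left-hand side is at most $4a+4+|N[\m^2]|$.
Hence
$$2\nu\geq8a-1+\bigl(|\m^2N|-a\bigr).$$
This proves that $\nu\geq4a-\frac12$.
In view of \eqref{nu} it also shows that if $a\geq2$ then $|\m^2N|=a$.
In that event $\m^2N$ agrees with the socle up to negligible spaces, so $|\m^3N|=0$.

These conclusions hold for every extremal module.
Suppose that $|z^3N|>0$ for some linear form $z$ over $k_0$, and let $N'$ be as in Lemma \ref{short}(b).
By Lemmas \ref{curve} and \ref{uone}, both $N'/\n N'$ and $N'[\n]$ have the same size as $N'/\m N'$.
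Thus $|N'/\m N'|\geq2$, and so $|\m^3N'|=0$.
This contradicts $|z^3N'|>0$.
The cubes of linear forms span all cubic forms, so $|\m^3N|=0$.
Almost all of $\m^2N$ therefore lies in the socle, and $|\m^2N|=a$.
\end{proof}

\section{Radical layers}

In the next two lemmas $N$ is an individual module with $\m^4N=0$.
Put $M_i=\m^iN/\m^{i+1}N$ and $s_i=\dim M_i$, and let $V$ be the space of linear forms.
We attach two numbers to the multiplication map $B:V\otimes M_1\to M_2$.
The first is the corank of the Koszul map,
$$\sigma=\dim\coker\bigl(\Lambda^2V\otimes M_1\to V\otimes M_2\bigr).$$
This cokernel maps onto $M_3$, so $s_3\leq\sigma$.
The second, $\gamma$, is the codimension in $\Hom_k(V\otimes M_1,M_2)$ of the smallest closed $\GL(s_1)\times\GL(s_2)$-stable subset which is defined over $k_0$ and contains $B$.

\begin{lemma}\label{layers}
$\delta(N)\leq Q(s_0,s_1,s_2)+s_0\sigma-\gamma+s_3\,e(k,N/\m^3N)$.
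\end{lemma}

\begin{proof}
We count the parameters in the matrices of $N$ for a basis adapted to the radical filtration.
The blocks from $M_1$ to $M_2$ contribute at most $3s_1s_2-\gamma$.
The images under the three matrices of a basis vector of $M_0$ give an element of the kernel of the Koszul map, which has dimension $3s_1-3s_2+\sigma$.
The blocks from $M_0$ to $M_2$ contribute at most $3s_0s_2$.
The total so far is at most $3s_0s_1+3s_1s_2+s_0\sigma-\gamma$.

Each of the last $s_3$ rows of the three matrices is a cocycle for an extension of $N/\m^3N$ by $k$.
It lies in a space of dimension $n-s_3+e(k,N/\m^3N)$.
To bound $\delta(N)$ we subtract the dimension of the stabilizer of the filtration, which is $\dim P_{(s_0,s_1,s_2)}+s_3n$.
\end{proof}

We must show that the gain from $\sigma$ is outweighed by $\gamma$.

\begin{lemma}\label{corank}
For every integer $j$ with $0\leq j\leq\sigma$ there are integers $t_1,t_2$ such that $0\leq t_1\leq2t_2\leq6j$ and
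$$17t_2-7t_1\geq\tfrac{81}{10}\,j,\qquad\gamma\geq t_2(3s_1-s_2)-t_1s_1-3t_1t_2 .$$
\end{lemma}

\begin{proof}
Adjoin to $M_0\oplus M_1\oplus M_2$, in degree 3, a $j$-dimensional quotient of the cokernel of the Koszul map.
The result is a graded module generated in degree zero.
Divide it by the largest graded submodule which is zero in degree 3.
Call the quotient $R$, and put $t_i=\dim R_i$.
Then $R$ is generated by $R_0$, and $R^*$ is generated by $R_3^*$.
In particular $t_2\leq3j$.

The map $B$ carries a subspace of codimension $t_1$ in $M_1$ into a subspace of codimension $t_2$ in $M_2$.
For fixed subspaces this imposes $3(s_1-t_1)t_2$ linear conditions, and the subspaces depend on at most $t_1s_1+t_2s_2$ parameters.
This proves the bound for $\gamma$.

Let $r$ be the rank of a general $z\in V$ as a map $R_1\to R_2$.
Put $f=t_2-r$ and $f'=t_1-r$.
We claim that
\begin{equation}\label{rank}
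r\geq f+f' .
\end{equation}
On the projective plane of lines in $V$, let ${\mathcal G}$ and ${\mathcal G}'$ be the cokernels, modulo torsion, of
$$R_1\otimes{\mathcal O}(-1)\to R_2\otimes{\mathcal O}\qquad\mbox{and}\qquad R_2^*\otimes{\mathcal O}(-1)\to R_1^*\otimes{\mathcal O}.$$
They have ranks $f$ and $f'$.
Both are quotients of direct sums of copies of $\Sym^2{\mathcal Q}$, where ${\mathcal Q}=(V\otimes{\mathcal O})/{\mathcal O}(-1)$.
This bundle has rank 3 and degree 3.
It is semistable, by the usual argument for homogeneous bundles (cf. \cite{ram}): the maximal destabilizing subsheaf is $\GL(V)$-stable, and the isotropy representation on a fibre is irreducible because the characteristic is not 2.
Hence $\deg{\mathcal G}\geq f$ and $\deg{\mathcal G}'\geq f'$.

Restrict to a general line, and put the resulting pencil of maps $R_1\to R_2$ in Kronecker normal form.
A block $k^d\to k^{d+1}$ contributes ${\mathcal O}(d)$ to ${\mathcal G}$, a block $k^{d+1}\to k^d$ contributes ${\mathcal O}(d)$ to ${\mathcal G}'$, and each contributes $d$ to $r$.
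Square blocks contribute to neither sheaf.
Thus $r\geq\deg{\mathcal G}+\deg{\mathcal G}'$, which proves \eqref{rank}.
It follows that $t_1\leq2r\leq2t_2$.

For a graded $k[x,y]$-module $A$ generated in degree zero, $\dim A_i/(i+1)$ is non-increasing.
(Passing to initial terms reduces this to the evident case of a quotient of $k[x,y]$ by a monomial ideal.)
Apply this to $R/zR$ and $R^*/zR^*$.
It shows that the cokernel of $z:R_2\to R_3$ has dimension at most $\frac43f$, and that the kernel has dimension at least $\frac23f'$.
Hence $j\leq r+\frac73f-\frac23f'$, and by \eqref{rank}
$$17t_2-7t_1-\tfrac{81}{10}j\geq\tfrac1{10}(19r-19f-16f')\geq0 .$$
\end{proof}

This yields the asymptotic form of the Theorem.

\begin{lemma}\label{asymptotic}
We have $c=1/15$.
If $N$ is extremal, then its first three radical layers have sizes $2,\frac72,2$, and the number $\sigma$ attached to $N/\m^3N$ is $o(n)$.
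\end{lemma}

\begin{proof}
By Lemma \ref{three} and the remark after Lemma \ref{count}, we may assume that $\m^3N=0$.
The layers then have sizes $a,b,a$, where $b=\nu-2a\geq2a-\frac12$.
Put $\bar\sigma=\lim\sigma/(2cn)$ and $\bar\gamma=\lim\gamma/(2cn)^2$.
Since $\delta(N)/(2cn)^2\to\nu/2$, Lemma \ref{layers} gives
\begin{equation}\label{quadratic}
\nu/2\leq Q(a,b,a)+a\bar\sigma-\bar\gamma .
\end{equation}
The space $\Hom(\m,\m N)$ has dimension $(3s_1-3s_2+\sigma)+3s_2$.
It lies in $\Hom(\m,N)$, which has size $\nu+a+1$ by \eqref{eformula} and \eqref{betti}.
Thus $\bar\sigma\leq3a-2b+1$.
Substituting in \eqref{quadratic}, we find
$$\bar\gamma\leq b\bigl(2a-\tfrac12-b\bigr)\leq0 .$$

Suppose $\bar\sigma>0$, and apply Lemma \ref{corank} with $j=[\epsilon n]$ for a small fixed $\epsilon>0$.
It gives $t_2\geq j/3$ and $\gamma\geq t_2(s_1-s_2-18j)$.
Since $b-a\geq a-\frac12\geq\frac12$, this forces $\bar\gamma>0$, a contradiction.
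So $\bar\sigma=0$.
By \eqref{quadratic} and \eqref{square},
$$\nu/2\leq Q(a,b,a)\leq\nu^2/15 .$$
Comparing with \eqref{nu}, we obtain $\nu=15/2$ and equality throughout.
Now \eqref{square} gives $15b=7\nu$.
\end{proof}

\section{Components of maximal dimension}

We return to ordinary limits.
By Lemmas \ref{lower} and \ref{asymptotic}, $\delta(n)/n^2\to1/15$.
Call an $n$-dimensional module $N$ {\it maximal} if $\delta(N)=\delta(n)$.
Any sequence of maximal modules with $n\to\infty$ is extremal.
The limits found above are the same for all such sequences, so they hold uniformly.
Writing $s_i=\dim\m^iN/\m^{i+1}N$, we therefore have, for maximal $N$,
\begin{equation}\label{limits}
(s_0,s_1,s_2)=\tfrac n{15}(4,7,4)+o(n),\qquad e(k,N)=\tfrac{6n}{15}+o(n),\qquad\sigma=o(n).
\end{equation}

\begin{lemma}\label{exact}
If $n$ is sufficiently large and $N$ is maximal, then $\m^3N=0$ and $\sigma=0$.
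\end{lemma}

\begin{proof}
Lemma \ref{count}(b), applied to a generic extension of $k$ by $N$, gives
\begin{equation}\label{step}
\delta(n+1)-\delta(n)\geq e(k,N)-s_0-1=\tfrac{2n}{15}+o(n).
\end{equation}
Let $z$ be a non-zero linear form over $k_0$, and let $t$ be the size of its largest Jordan block on $N$.
Apply Lemma \ref{blocks} with $m=1$.
Since $\delta(n)\leq\delta(N')+2n$, we have $t=o(n)$, and the modules $N'$ form an extremal sequence.
By Lemmas \ref{curve}, \ref{uone} and \ref{asymptotic}, both $N'/\n N'$ and $N'[\n]$ have dimension $\frac{4n}{15}+o(n)$.
Hence
$$\delta(n)-\delta(n-t)\leq\tfrac{8n}{15}+o(n).$$
Comparing with \eqref{step}, we see that $t\leq4$ for large $n$.
As the characteristic is not 2 or 3, the fourth powers of finitely many linear forms over $k_0$ span all quartic forms.
So $\m^4N=0$ for large $n$.

We can now use Lemmas \ref{layers} and \ref{corank}.
Taking $j=\sigma$ in the latter and using \eqref{limits}, we get $\gamma\geq(\frac{81}{10}-o(1))\frac n{15}\sigma$.
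By \eqref{square}, $Q(s_0,s_1,s_2)\leq(n-s_3)^2/15$.
Also $s_3\leq\sigma=o(n)$, so $e(k,N/\m^3N)=\frac{6n}{15}+o(n)$.
Therefore
$$\delta(n)\leq\frac{n^2}{15}+\frac n{15}\Bigl(-2s_3+4\sigma-\frac{81}{10}\sigma+6s_3+o(1)\sigma\Bigr)
\leq\frac{n^2}{15}-\Bigl(\frac1{150}-o(1)\Bigr)n\sigma .$$
But $\delta(n)\geq q(n)>n^2/15-2$.
So $\sigma=0$ for large $n$, and then $s_3=0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $n$ be large, and let $N$ be a generic point over $k_0$ of a component of $\C_3(\N)$ of maximal dimension.
By Lemmas \ref{exact} and \ref{layers}, $N$ lies in some $\C(s)$ with $\delta(n)\leq Q(s)\leq q(n)$.
By Lemma \ref{lower} we have $\delta(n)=q(n)$, and $s$ is optimal.

Conversely, let $s$ be optimal.
By Lemma \ref{lower}, $\C(s)$ is non-empty and each of its components has dimension $n^2+q(n)$.
Their generic points are maximal, and so have $\sigma=0$.
The locus $\sigma=0$ in $X_s$ is a vector bundle over an open subset of the space of maps $B$, and is therefore irreducible.
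It follows that $\C(s)$ is irreducible.
The sets $\C(s)$ are locally closed and disjoint, so their closures are distinct.
This proves (a).

For (b), consider the triples in $\C_3(\g)$ with $l$ distinct joint eigenvalues, of multiplicities $n_1,\ldots,n_l$.
They form a set of dimension $n^2+\sum_j(\delta(n_j)+3)$.
By (a) there is a constant $C$ such that $\delta(j)+3\leq j^2/15+C$ for all $j$.
Moreover $n^2-\sum n_j^2=\sum n_j(n-n_j)\geq(l-1)n$.
So the dimension is at most $\frac{16}{15}n^2-\frac{(l-1)n}{15}+Cl$.
For large $n$ and any $l\geq2$ this is less than $n^2+q(n)+3$, which is the value for $l=1$.
\end{proof}

\begin{proof}[Proof of the Corollary]
The components in part (a) of the Theorem consist of modules killed by $\m^3$.
They are therefore contained in $\C_3(\N_1)$, which proves (a).

The commuting pairs whose centralizer has dimension $j$ form a locally closed set $\C^{(j)}$, consisting of orbits of dimension $n^2-j$.
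By definition the number of parameters is the maximum of $\dim\C^{(j)}-n^2+j$.
The inverse image of $\C^{(j)}$ in $\C_3(\g)$ has dimension $\dim\C^{(j)}+j$, and (b) follows.

The commuting triples equipped with $d$ generators of the corresponding module form a principal $G$-bundle over the Quot scheme \cite[Prop. 3.7]{js}.
They form an open subset of $\C_3(\g)\times(k^n)^d$.
For large $n$ it meets the components of maximal dimension, since $s_0\leq n/3\leq d$ for optimal $s$.
This proves (c).
\end{proof}

\begin{rk}
Some restriction on $n$ is necessary.
The triples whose first matrix is regular give components of $\C_3(\N)$ and $\C_3(\g)$ of dimensions $n^2+n-2$ and $n^2+2n$ respectively.
Hence part (a) of the Theorem fails for $n=12$, and part (b) fails for $n=28$.
Our families attain these dimensions at $n=13$ and $n=29$, which are the reducibility bounds recorded in \cite[\S2.1]{jel}.
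We do not know the least $n$ from which the dimension formulas hold.
Lemma \ref{lower} is valid in all characteristics, but we have not proved the upper bound in characteristics 2 and 3.
\end{rk}

\end{document}
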